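\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}^2}
\newcommand{\CPb}{\overline{\mathbb{C}\mathbb{P}^2}}

\title{Exotic 4-manifolds that are not related by torus surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R55. Secondary: 57K41, 57R65}
\keywords{4-manifolds; Seiberg--Witten simple type; logarithmic transformations; corks}

\begin{document}

\begin{abstract}
We show that there are homeomorphic simply connected smooth 4-manifolds that cannot be connected by any sequence of torus surgeries keeping the Betti numbers fixed. This remains true if one may also twist, any number of times, along corks from a given finite list. The examples can be taken to be contractible or to have lens space boundary. For closed 4-manifolds we obtain an analogous result for null-homologous tori when the identification of homology is fixed. The obstruction comes from the failure of Seiberg--Witten simple type when $b_2^+=1$.
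\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The simple type conjecture predicts that, on a closed 4-manifold with $b_2^+>1$, only zero-dimensional moduli spaces contribute to the Seiberg--Witten invariant (\cite[Conjecture 1.6.2]{KM07}). Kato, Nakamura and Yasui~\cite{KNY} proved it modulo 2 under a condition on the cohomology ring. With Kishimoto, they later bounded the dimensions that can occur \cite{KKNY1} and proposed a stable cohomotopy version \cite{KKNY2}. When $b_2^+=1$, the wall-crossing formula produces non-zero invariants in arbitrarily large dimensions, so simple type fails.

In this paper, we show that the extent of this failure is a very stable feature of a smooth structure, and we apply this to the following problem. A \textit{torus surgery}, or generalized logarithmic transformation, removes a copy of $T^2\times D^2$ from the interior of a 4-manifold and glues it back by any diffeomorphism of $T^3$. Luttinger surgery is a special case, and knot surgery \cite{FS98} is a composition of torus surgeries that preserve homology.

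\begin{problem}[Stern~\cite{St06}; cf.\ \cite{FPS07,BS13}]\label{prob:Stern}
Are any two homeomorphic simply connected smooth 4-manifolds related by a sequence of torus surgeries? Can the intermediate manifolds be taken to be simply connected?
\end{problem}

The problem was posed for closed manifolds. Baykur and Sunukjian~\cite{BS13} answered the first question affirmatively, by sequences that pass through manifolds with larger $b_1$ and $b_2$. As far as we know, no obstruction to the second question has been found, with or without boundary. We give one.

Unless stated otherwise, 4-manifolds are smooth, compact, connected and oriented, and diffeomorphisms preserve orientations. We allow a second kind of move, which includes cork twists.

\begin{definition}
Let $\Y$ be a finite, possibly empty, set of oriented integral homology 3-spheres. A \textit{$\Y$-replacement} removes an integral homology 4-ball with boundary in $\Y$ from the interior of a 4-manifold, and glues in any integral homology 4-ball with the same boundary. Two 4-manifolds with $b_1=0$ are \textit{$\Y$-related} if they are joined by a finite sequence of torus surgeries, $\Y$-replacements and diffeomorphisms in which every intermediate manifold has $b_1=0$.
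\end{definition}

The tori need not be null-homologous, and the intermediate manifolds may have any fundamental group with finite abelianization. Let $D_m$ denote the disk bundle over $S^2$ with Euler number $m$. Our main result is the following.

\begin{theorem}\label{intro:thm:lens}
For any finite set $\Y$ and any $k\geq 1$, there are positive integers $m,n$ and 4-manifolds $V_1,\dots,V_k$ homeomorphic to $V_0=D_m\#n\CPb$ such that no two of $V_0,V_1,\dots,V_k$ are $\Y$-related. If $\Y$ is empty and $k=1$, one can take $m=61$ and $n=46$.
\end{theorem}

The examples are explicit. Each $V_j$ is the exterior of an embedded sphere in a rational surface, obtained by blowing up a nodal sphere in $\CP$. In the case $(m,n)=(61,46)$, this nodal sphere has degree $11$. The same phenomenon occurs for contractible manifolds.

\begin{theorem}\label{intro:thm:contractible}
For any finite set $\Y$, there are two homeomorphic contractible 4-manifolds that are not $\Y$-related. In particular, they cannot be joined by torus surgeries through rational homology balls.
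\end{theorem}

Neither theorem fixes an identification of the boundaries. Since $\Y$ is arbitrary, they also show that torus surgeries and finitely many corks do not generate all exotic smooth structures on manifolds with boundary.

We next consider closed manifolds. Put $R_N=\CP\#N\CPb$. A surgery on a rationally null-homologous torus between closed manifolds with $b_1=0$ induces a canonical isometry of their real intersection forms (Proposition~\ref{proof:prop:torus}).

\begin{theorem}\label{intro:thm:closed}
For each $N\geq 18$, there are infinitely many homeomorphisms $f_1,f_2,\dots$ of $R_N$ with the following property. If $i\neq j$, then no sequence of surgeries on rationally null-homologous tori and diffeomorphisms, going from $R_N$ to $R_N$ through manifolds with $b_1=0$, induces $(f_j^{-1}f_i)_*$ on $H_2(R_N;\R)$.
\end{theorem}

Thus the topological manifold $R_N$ has infinitely many isotopy classes of smooth structures that are pairwise inequivalent under such surgeries. These structures are all diffeomorphic, so Theorem~\ref{intro:thm:closed} does not settle Problem~\ref{prob:Stern} for closed manifolds up to diffeomorphism. That case is left open here.

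The proofs rest on an integer that we call the \textit{depth}. For a manifold with $b_2^+=1$ and lens space boundary, it is roughly the largest dimension of a basic class, minimized over all chambers compatible with the boundary. Positive depth rules out homologically essential tori of square zero. A surgery on any other torus changes the invariants by those of a manifold of simple type, and so preserves the depth.

\begin{remark}
(1) Morgan and Szab\'o~\cite{MS99} used the high-dimensional invariants of rational surfaces to show that $h$-cobordisms can have arbitrarily large complexity. We take this idea from their work, and Proposition~\ref{proof:prop:ball} is a form of their argument. Ladu~\cite{La1,La2} recast it in monopole Floer homology and obtained non-universality results for corks. What we add is the treatment of torus surgeries, and the depth, which does not depend on a marking of the homology.

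(2) The condition $b_1=0$ on the intermediate manifolds cannot be dropped. A suitable surgery on an unknotted torus in a ball adds a summand $(S^1\times S^3)\#(S^2\times S^2)$ (see \cite{BS13}), and homeomorphic oriented 4-manifolds become diffeomorphic after adding enough copies of $S^2\times S^2$ \cite{Go84}.
\end{remark}

\section{Proofs}

\subsection{Seiberg--Witten invariants and tori}

For a closed 4-manifold $X$, we identify $H^2(X;\R)$ with $H_2(X;\R)$ and put
\[
d_X(c)=\tfrac14\bigl(c^2-2\chi(X)-3\sigma(X)\bigr)
\]
for $c\in H^2(X;\R)$. The invariant $SW_X(\s)$ of a spin$^c$ structure $\s$ is the evaluation of $U^{d/2}$ on the moduli space, where $d=d_X(c_1(\s))$. It is zero unless $d$ is even and non-negative.

Suppose that $b_1(X)=0$ and $b_2^+(X)=1$, and put
\[
P(X)=\{h\in H^2(X;\R)\mid h\neq 0,\ h^2\geq 0\}.
\]
Let $h\in P(X)$ and $c=c_1(\s)$, and assume $c\cdot h\neq 0$. For a metric $g$, let $\omega_g$ be a harmonic self-dual form with $\omega_g\cdot h>0$. The pairs $(g,\eta)$ of a metric and a perturbation with no reducible solution form two chambers, distinguished by the sign of $(2\pi c+[\eta])\cdot\omega_g$. We write $SW_{X,h}(\s)$ for the invariant in the chamber where this sign is that of $c\cdot h$. It is the small-perturbation invariant of any metric whose period point is close to $h$, and it does not change when $h$ is replaced by $-h$. Fixing a homology orientation, we set
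\[
SW_{X,h}(c)=\sum_{\s} SW_{X,h}(\s),
\]
where the sum is over the finitely many $\s$ whose real Chern class is $c$.

We use four known results. Let $H,E_1,\dots,E_N$ be the standard basis of $H_2(R_N;\Z)$, so that $d_{R_N}(c)=(c^2+N-9)/4$. The first result follows from the wall-crossing formula and the existence of positive scalar curvature metrics with period point arbitrarily close to $H$.

\begin{theorem}[\cite{KM94,LL95}]\label{proof:thm:rational}
Let $c$ be a characteristic class of $R_N$, and let $h\in P(R_N)$ satisfy $h\cdot H>0$ and $c\cdot h\neq 0$. Then $SW_{R_N,h}(c)\neq 0$ if and only if $d_{R_N}(c)\geq 0$ and $(c\cdot h)(c\cdot H)<0$.
\end{theorem}

The next two are the genus one cases of adjunction inequalities.

\begin{theorem}[\cite{KM94,OS00}]\label{proof:thm:adjunction}
Let $X$ be closed with $b_1=0$ and $b_2^+=1$. Suppose that an embedded torus of square zero represents a non-zero class $f\in H_2(X;\R)$. Then $SW_{X,f}(\s)=0$ whenever $c_1(\s)\cdot f\neq 0$.
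\end{theorem}

\begin{theorem}[{\cite{OS00}; see also \cite{MW}}]\label{proof:thm:simple}
Let $X$ be closed with $b_2^+>1$. If $X$ contains an embedded torus of square zero that is non-zero in $H_2(X;\R)$, then $SW_X(\s)=0$ whenever $d_X(c_1(\s))>0$.
\end{theorem}

Indeed, Ozsv\'ath and Szab\'o show that if $SW_X(\s)\neq 0$, then every embedded surface $\Sigma$ of genus $g\geq 1$ that has non-negative square and is non-zero in $H_2(X;\R)$ satisfies
\[
|c_1(\s)\cdot\Sigma|+\Sigma\cdot\Sigma+d_X(c_1(\s))\leq 2g-2.
\]

The last result is the product formula along $T^3$. Let $M$ be a 4-manifold with $\partial M=T^3$. For a primitive class $\gamma\in H_1(\partial M;\Z)$, let $M(\gamma)$ be the closed manifold obtained by gluing in $T^2\times D^2$ so that $\gamma$ bounds a meridian disk.

\begin{theorem}[Morgan--Mrowka--Szab\'o~\cite{MMS97}]\label{proof:thm:MMS}
Suppose that $b_2^+(M)\geq 1$, and let $\mathfrak{t}$ be a spin$^c$ structure on $M$ whose Chern class vanishes on $\partial M$. Then, with the homology orientations induced from one of $M$,
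\[
\gamma\longmapsto\sum_{\s|_M=\mathfrak{t}}SW_{M(\gamma)}(\s)
\]
is the restriction of a linear function on $H_1(\partial M;\Z)$. Here, for all the fillings with $b_2^+=1$, the invariants are taken in the chamber given by one fixed orientation of a maximal positive subspace of $H_2(M;\R)$.
\end{theorem}

\subsection{The depth}

We first show that the invariants of positive dimension survive surgery on a null-homologous torus.

\begin{proposition}\label{proof:prop:torus}
Let $X$ be closed with $b_1=0$ and $b_2^+=1$. Let $X'$ be obtained from $X$ by surgery on a torus $T$ that is zero in $H_2(X;\R)$, and suppose that $b_1(X')=0$. Let $M$ be the exterior of $T$.
\begin{enumerate}
\item The inclusions of $M$ identify both $H_2(X;\R)$ and $H_2(X';\R)$ isometrically with the quotient of $H_2(M;\R)$ by the radical of its intersection form.
\item Under this identification, if $h\in P(X)$, $c\cdot h\neq 0$ and $d_X(c)>0$, then $SW_{X,h}(c)\neq 0$ if and only if $SW_{X',h}(c)\neq 0$.
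\end{enumerate}
\end{proposition}

\begin{proof}
All the fillings $M(\gamma)$ have the same Euler characteristic and signature. Writing $T_\gamma$ for the core torus of $M(\gamma)$, we have the exact sequence
\[
H_2(M;\R)\to H_2(M(\gamma);\R)\xrightarrow{\ \cdot\, T_\gamma\ }\R\xrightarrow{\ 1\mapsto\gamma\ }H_1(M;\R)\to H_1(M(\gamma);\R)\to 0.
\]
Applied to $X$, it shows that $H_1(M;\R)$ is one-dimensional and generated by the meridian of $T$. Let
\[
p\colon H_1(\partial M;\Z)\to H_1(M;\Z)/\mathrm{Torsion}\cong\Z
\]
be induced by the inclusion. There are two cases.

If $p(\gamma)\neq 0$, then $b_1(M(\gamma))=0$ and $H_2(M;\R)\to H_2(M(\gamma);\R)$ is onto. Its kernel is the radical, because the intersection form of a closed manifold is non-degenerate. If $p(\gamma)=0$, then $b_1(M(\gamma))=1$, and therefore $b_2^+(M(\gamma))=2$. In this case $T_\gamma$ is non-zero in $H_2(M(\gamma);\R)$, and the quotient of $H_2(M;\R)$ by its radical is $T_\gamma^\perp/\langle T_\gamma\rangle$. Both $X$ and $X'$ belong to the first case, which proves (1).

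Now fix $c$ and $h$ as in (2). For primitive $\gamma$, let $F(\gamma)$ be the sum of $SW_{M(\gamma)}(\s)$ over all $\s$ whose real Chern class restricts to $c|_M$. When $p(\gamma)\neq 0$, we use the chamber determined by $h$, so that $F(\gamma)=SW_{M(\gamma),h}(c)$. The class $c|_M$ vanishes on $\partial M$, and only finitely many spin$^c$ structures on $M$ have this real Chern class. Adding up Theorem~\ref{proof:thm:MMS} over them, we see that $F$ extends to a linear function on $H_1(\partial M;\Z)$.

Suppose that $p(\gamma)=0$ and that $\s$ occurs in $F(\gamma)$. Then $c_1(\s)\cdot T_\gamma=0$, and $c_1(\s)$ projects to $c$ in $T_\gamma^\perp/\langle T_\gamma\rangle$. Hence $c_1(\s)^2=c^2$, and the virtual dimension of $\s$ is $d_X(c)>0$. Theorem~\ref{proof:thm:simple} applies to $M(\gamma)$ and gives $F(\gamma)=0$. Since $\ker p$ is generated by primitive classes, $F$ is a rational multiple of $p$. Thus $F$ vanishes either on all the classes with $p\neq 0$ or on none of them. This proves (2).
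\end{proof}

For a $\Y$-replacement, the common part also identifies the two homology groups, and it identifies the two sets of spin$^c$ structures.

\begin{proposition}\label{proof:prop:ball}
For each finite set $\Y$, there is an integer $\ell=\ell(\Y)\geq 0$ with the following property. Let $X$ be closed with $b_1=0$ and $b_2^+=1$, and let $X'$ be obtained from $X$ by a $\Y$-replacement. If $h\in P(X)$, $c\cdot h\neq 0$ and $d_X(c)>\ell$, then $SW_{X,h}(c)=\pm SW_{X',h}(c)$.
\end{proposition}

\begin{proof}
We use the monopole Floer homology of \cite{KM07}. For $Y\in\Y$, the reduced group is the kernel of $p_*\colon\widehat{HM}_\bullet(Y)\to\overline{HM}_\bullet(Y)$. It is finitely generated and $U$ lowers its integer grading, so it is annihilated by a power of $U$. Choose $r\geq 0$ such that $U^r$ annihilates it for every $Y\in\Y$, and put $\ell=2r$.

Write $X=M\cup_YB$ and $X'=M\cup_YB'$. The homology balls $B$ and $B'$ have relative invariants $\psi_B,\psi_{B'}\in\widehat{HM}_\bullet(Y)$. Their images under $p_*$ generate the same infinite cyclic graded piece of $\overline{HM}_\bullet(Y)$ (\cite[Section 39.1]{KM07}). With suitable homology orientations, $\psi_B-\psi_{B'}$ therefore lies in the reduced group, and $U^r\psi_B=U^r\psi_{B'}$.

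Let $\s$ have real Chern class $c$, and put $d=d_X(c)$. Attach a cylindrical end to $M$ and choose a perturbation on it with no reducible solution. This choice determines corresponding chambers for $X$ and $X'$ when the neck is long, and either chamber can be obtained. We take the one determined by $h$. The perturbation defines a relative invariant $\psi_M$ of $(M,\s|_M)$, and the gluing formula (\cite[Sections 27.3--27.5]{KM07}) reads
\[
SW_{X,h}(\s)=\langle\psi_M,U^{d/2}\psi_B\rangle,\qquad
SW_{X',h}(\s)=\langle\psi_M,U^{d/2}\psi_{B'}\rangle.
\]
These agree when $d\geq 2r$. Summing over $\s$ finishes the proof.
\end{proof}

From now on, $\ell=\ell(\Y)$ denotes this integer, with $\ell=0$ when $\Y$ is empty.

\begin{definition}
Let $X$ be closed with $b_1=0$ and $b_2^+=1$, and let $\alpha\in H_2(X;\R)$ satisfy $\alpha^2<0$. For $h\in P(X)$, put
\[
\delta_h(X)=\sup\Bigl(\{0\}\cup\bigl\{d_X(c)\ \big|\ c\cdot h\neq 0,\ SW_{X,h}(c)\neq 0\bigr\}\Bigr).
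\]
The \textit{depth} of $(X,\alpha)$ is
\[
\delta(X,\alpha)=\inf\{\delta_h(X)\mid h\in P(X),\ h\cdot\alpha=0\}.
\]
\end{definition}

\begin{theorem}\label{proof:thm:depth}
Suppose that $\delta(X,\alpha)>\ell$. Let $X'$, with $b_1(X')=0$, be obtained from $X$ by a torus surgery or a $\Y$-replacement performed in the complement of a cycle representing $\alpha$. Then $b_2^+(X')=1$ and $\delta(X',\alpha)=\delta(X,\alpha)$.
\end{theorem}

\begin{proof}
Both moves preserve $\chi$ and $\sigma$, so $b_2^+(X')=1$. Suppose that the move is a surgery on a torus whose class $f\in H_2(X;\R)$ is non-zero. Then $f\in P(X)$ and $f\cdot\alpha=0$. Theorem~\ref{proof:thm:adjunction} gives $\delta_f(X)=0$, and hence $\delta(X,\alpha)=0$. This contradicts the assumption.

Therefore Proposition~\ref{proof:prop:torus} or Proposition~\ref{proof:prop:ball} applies. The resulting isometry preserves $\alpha$, and for every $h$ it preserves the set of classes $c$ with $c\cdot h\neq 0$, $d_X(c)>\ell$ and $SW_{X,h}(c)\neq 0$. If $h\cdot\alpha=0$, then $\delta_h(X)>\ell$, and so $\delta_h(X')=\delta_h(X)$.
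\end{proof}

\subsection{Spheres in rational surfaces}

Let $a\geq 5$ be odd, and put
\[
e=2a+1,\qquad \nu=\tfrac12(e-1)(e-2)=2a^2-a.
\]
Take $e$ lines in general position in $\CP$, and smooth the $e-1$ intersection points that lie on one of them. The result is an immersed sphere of degree $e$ with $\nu$ positive double points. Blow up these double points, then $t\geq 1$ further points of the sphere, and finally $N-\nu-t\geq 0$ points away from it. The proper transform is an embedded sphere in $R_N$ representing
\[
\alpha_a=eH-2(E_1+\dots+E_\nu)-(E_{\nu+1}+\dots+E_{\nu+t}).
\]
Its square is $-m$, where $m=e^2-6e+4+t$. The exceptional sphere $E_{\nu+1}$ meets it transversely in one point, so its exterior is simply connected.

For comparison, let $m$ be any positive odd integer. Then $R_1$ is an $S^2$-bundle over $S^2$ having disjoint sections of squares $-m$ and $m$, in the classes
\[
\alpha_0=-\tfrac{m-1}{2}H+\tfrac{m+1}{2}E_1,\qquad h_0=\tfrac{m+1}{2}H-\tfrac{m-1}{2}E_1.
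\]
After $N-1$ blow-ups away from the first section, its exterior in $R_N$ is $D_m\#(N-1)\CPb$.

\begin{lemma}\label{proof:lem:computation}
We have $\delta(R_N,\alpha_0)=0$ and
\[
\frac{a^2-9}{4}\leq\delta(R_N,\alpha_a)<\frac{a^2}{2}.
\]
\end{lemma}

\begin{proof}
We begin with the lower bound. Let $h=x_0H-\sum x_iE_i\in P(R_N)$ be orthogonal to $\alpha_a$. Since $x_0\neq 0$, we may assume that $x_0>0$. The coefficients of the $E_i$ in $\alpha_a$ have absolute value at most $2$, so $h\cdot\alpha_a=0$ gives $ex_0\leq 2\sum|x_i|$. Choose $\epsilon_i=\pm1$ with $\epsilon_ix_i=|x_i|$, and consider the characteristic class $c=aH-\sum\epsilon_iE_i$. It satisfies
\[
c\cdot H>0,\qquad c\cdot h=ax_0-\sum|x_i|\leq\Bigl(a-\frac e2\Bigr)x_0<0,\qquad d_{R_N}(c)=\frac{a^2-9}{4}.
\]
By Theorem~\ref{proof:thm:rational}, $SW_{R_N,h}(c)\neq 0$. As $h$ was arbitrary, the lower bound follows.

For the upper bound, take $h=H-x(E_1+\dots+E_\nu)$ with $x=e/(2\nu)$. Then $h\cdot\alpha_a=0$. Since $4\nu-e^2=e^2-6e+4>0$, we have $x^2\nu<1$, and so $h^2>0$. Suppose that $c=bH-\sum c_iE_i$ satisfies $c\cdot h\neq 0$ and $SW_{R_N,h}(c)\neq 0$. By Theorem~\ref{proof:thm:rational}, after possibly replacing $c$ by $-c$, we have $0<b<x\sum_{i\leq\nu}c_i$. The Cauchy--Schwarz inequality gives $b^2<\sum_{i\leq\nu}c_i^2$. All the $c_i$ are odd, so $c^2<-(N-\nu)$. Hence $4d_{R_N}(c)<\nu-9<2a^2$.

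Finally, take $h=h_0$, which is orthogonal to $\alpha_0$. If $c\cdot h_0\neq 0$ and $SW_{R_N,h_0}(c)\neq 0$, then in the same way we may assume that $0<(m+1)b<(m-1)c_1$. This gives $c^2<-(N-1)$ and $d_{R_N}(c)<0$, which is impossible. Hence $\delta_{h_0}(R_N)=0$.
\end{proof}

To compare the exteriors topologically, we need an arithmetic lemma.

\begin{lemma}\label{proof:lem:lattice}
Let $m$ be an odd prime and let $N\geq 3$. If $\alpha,\alpha'\in H_2(R_N;\Z)$ are non-characteristic classes of square $-m$, then some isometry of $H_2(R_N;\Z)$ takes $\alpha$ to $\alpha'$.
\end{lemma}

\begin{proof}
Both classes are primitive, since $m$ is prime. Their orthogonal complements $L$ and $L'$ are indefinite lattices of rank $N$ and determinant $\pm m$. They are odd because $\alpha$ and $\alpha'$ are not characteristic, and they are rationally isometric by Witt cancellation.

We claim that they lie in the same genus. At primes other than $2$ and $m$, they are unimodular with the same rank and determinant. At $2$, they are odd unimodular lattices in the same quadratic space, and hence are isometric \cite[93:16]{OM}. At $m$, each is the sum of a unimodular lattice and a rank one $m$-modular lattice, and the determinants of these two summands are determined up to squares by the rational quadratic space. This proves the claim. An indefinite genus of rank at least $3$ and odd square-free determinant has only one class \cite[Chapter 15, Theorem 21]{CS}. Hence there is an isometry $L\to L'$.

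The lattice $H_2(R_N;\Z)$ is generated by $L\oplus\Z\alpha$ and a vector $y+\alpha/m$, where $y$ generates $L^*/L\cong\Z/m$ and $y^2\equiv 1/m$ modulo $\Z$. Define $y'$ similarly for $\alpha'$. Our isometry sends $y$ to $uy'$ modulo $L'$, where $u^2\equiv 1\pmod m$. Thus $u\equiv\pm1$, and after changing the sign of the isometry we may assume that $u\equiv 1$. It then extends to $H_2(R_N;\Z)$ by $\alpha\mapsto\alpha'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thm:lens}]
Choose odd integers $a_1,\dots,a_k\geq 5$ with $(a_1^2-9)/4>\ell$ and $a_{j+1}\geq 2a_j+1$. Let $e_j$ and $\nu_j$ be the corresponding numbers. Choose an odd prime $m$ larger than every $e_j^2-6e_j+4$, put $t_j=m-(e_j^2-6e_j+4)$, and choose $N\geq\max_j(\nu_j+t_j)$. We obtain embedded spheres of square $-m$ in $R_N$ representing $\alpha_0,\alpha_{a_1},\dots,\alpha_{a_k}$. Let $V_0,V_1,\dots,V_k$ be their exteriors, and put $n=N-1$. If $\Y$ is empty and $k=1$, we can take $a_1=5$. Then $e_1=11$ and $\nu_1=45$, and we can take $m=61$, $t_1=2$ and $N=47$.

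Each of these classes has an even coefficient, so none is characteristic. By Lemma~\ref{proof:lem:lattice}, any two of them are related by an isometry. It restricts to an isometry between the intersection forms of the exteriors, which is compatible with the identification of their boundaries given by the oriented normal bundles. The exteriors are smooth and simply connected. By Boyer's theorem \cite[Theorem 0.7 and Proposition 0.8]{Boy86}, the only remaining obstruction to realizing such an isometry by a homeomorphism lies in $H^1(\partial D_m;\Z/2)$. This group is zero, so the $V_j$ are homeomorphic.

Let $V$ be any 4-manifold with $b_1=0$, $b_2^+=1$ and $\partial V\cong\partial D_m$. Cap it off with the disk bundle of Euler number $-m$, and let $\delta(V)$ be the depth of the resulting closed manifold with respect to the class of the zero section. Every orientation-preserving diffeomorphism of the lens space $\partial D_m$ is isotopic to the identity or to complex conjugation \cite{Bo83}. Both extend over the disk bundle and preserve the class of the zero section up to sign. Hence $\delta(V)$ depends only on the diffeomorphism type of $V$.

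By Lemma~\ref{proof:lem:computation} and the choice of the $a_j$,
\[
0=\delta(V_0)\leq\ell<\delta(V_1)<\delta(V_2)<\dots<\delta(V_k).
\]
For $j\geq 1$, Theorem~\ref{proof:thm:depth} shows, by induction along the sequence of moves, that every manifold $\Y$-related to $V_j$ has depth $\delta(V_j)$. The theorem follows.
\end{proof}

\subsection{Contractible and closed manifolds}

\begin{proof}[Proof of Theorem~\ref{intro:thm:contractible}]
The previous proof provides a class $\alpha\in H_2(R_N;\Z)$ and an isometry $\varphi$ such that $\delta(R_N,\alpha)>\ell$ and $\delta(R_N,\varphi(\alpha))=0$. The isometry $\varphi$ is induced by an $h$-cobordism from $R_N$ to itself \cite{Wa64,Kr01}. By the cork theorem \cite{CFHS96,Ma96}, there are decompositions
\[
R_N=M\cup_YC_0,\qquad R_N=M\cup_YC_1,
\]
where $C_0$ and $C_1$ are contractible and the isometry induced by the common part $M$ is $\varphi$. By Freedman's theorem \cite{Fr82}, $C_0$ and $C_1$ are homeomorphic relative to $Y$.

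We remove the dependence on the boundary identification by the construction of Akbulut and Ruberman \cite[Section 2]{AR16}. It gives homology cobordisms $Z$ from $Y$ to a 3-manifold $Y'$, and $Z'$ from $Y'$ to $Y$, with the following properties.
\begin{itemize}
\item $Z\cup_{Y'}Z'$ is diffeomorphic to $Y\times[0,1]$ relative to the boundary.
\item The inclusion induces an isomorphism $\pi_1(Y)\to\pi_1(Z)$.
\item Every orientation-preserving diffeomorphism of $Y'$ extends to a diffeomorphism of $Z$ that is the identity on $Y$.
\end{itemize}
The manifolds $W_i=C_i\cup_YZ$ for $i=0,1$ are contractible and homeomorphic.

Suppose that they are $\Y$-related. Then moves in the interior turn $W_0$ into a manifold with boundary $Y'$ that is diffeomorphic to $W_1$. By the third property, we may assume that this diffeomorphism is the identity on $Y'$. Attach $Z'\cup_YM$ to every manifold in the sequence. By the first property, we obtain a sequence of closed manifolds with $b_1=0$ from $M\cup C_0$ to $M\cup C_1$, in which all the moves take place outside $M$. Represent $\alpha$ by a cycle in $M$. Theorem~\ref{proof:thm:depth} then gives $\delta(R_N,\varphi(\alpha))=\delta(R_N,\alpha)$, which is a contradiction.
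\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thm:closed}]
Let
\[
\mathbb{H}=\{h\in H_2(R_N;\R)\mid h^2=1,\ h\cdot H>0\},
\]
which is a hyperbolic space of dimension $N$. Let $\Gamma$ be the group of isometries of $H_2(R_N;\Z)$ that preserve $\mathbb{H}$, and put
\[
\mathcal{C}=\{h\in\mathbb{H}\mid\delta_h(R_N)=0\}.
\]
By Proposition~\ref{proof:prop:torus}, an element of $\Gamma$ induced by a sequence as in the statement preserves $\mathcal{C}$.

By Theorem~\ref{proof:thm:rational}, $\mathcal{C}$ is cut out by the inequalities $(c\cdot h)(c\cdot H)\geq 0$, where $c$ runs over the characteristic classes with $d_{R_N}(c)>0$. Hence it is closed and convex, and it contains $H$. The class
\[
c=5H-3E_1-E_2-\dots-E_N
\]
has $d_{R_N}(c)=2$ and $c^2=17-N<0$. Thus the hyperplane $c^\perp$ separates $\mathbb{H}$, and $\mathcal{C}\neq\mathbb{H}$.

The arithmetic group $\Gamma$ has finite covolume, so the limit set of any finite index subgroup is the whole sphere at infinity. Such a subgroup cannot preserve a non-empty proper closed convex subset of $\mathbb{H}$. We can therefore choose $\varphi_1,\varphi_2,\ldots\in\Gamma$ so that the sets $\varphi_i(\mathcal{C})$ are distinct. By Freedman's theorem, each $\varphi_i$ is induced by a homeomorphism $f_i$. If $i\neq j$, then $\varphi_j^{-1}\varphi_i$ does not preserve $\mathcal{C}$, and the theorem follows.
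\end{proof}

\end{document}
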